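\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{Mthm}{Main Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\PH}{PH}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\interior}{int}
\newcommand{\rs}{\mathrm{s}}
\newcommand{\ru}{\mathrm{u}}
\newcommand{\rc}{\mathrm{c}}
\newcommand{\rss}{\mathrm{ss}}
\newcommand{\ruu}{\mathrm{uu}}
\newcommand{\e}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
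\newcommand{\fD}{\mathfrak{D}}

\title[Hyperbolicity versus nonhyperbolic measures]{Hyperbolicity versus nonhyperbolic measures in the $C^r$ topology for partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider partially hyperbolic diffeomorphisms that preserve an orientation of their one-dimensional center bundle. For every $1\le r\le\infty$, we prove that a $C^r$-open and dense set of them consists of maps that are either uniformly hyperbolic or have an ergodic measure with a zero Lyapunov exponent. This settles a conjecture of D\'iaz and Gorodetski in this class. We assume neither transitivity nor dynamical coherence.

The proof joins pieces of orbits in two ways. First, a single parameter absorbs all the jumps of a pseudo-orbit. This yields a heterodimensional cycle near every nonhyperbolic map whose ergodic measures are all hyperbolic. Second, a blender created from the cycle lets us concatenate center-expanding and center-contracting pieces. This robustly yields a compact set of positive entropy on which the center derivatives stay bounded away from zero and infinity.
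\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask whether the failure of uniform hyperbolicity can be detected by an ergodic measure. For partially hyperbolic diffeomorphisms with an oriented one-dimensional center, we show that it can, on an open and dense set of maps and in every regularity class.

Call a diffeomorphism \emph{hyperbolic} if its chain recurrent set is hyperbolic, that is, if it satisfies Axiom~A and has no cycles. Call an ergodic measure \emph{nonhyperbolic} if one of its Lyapunov exponents vanishes. Consider the following three properties:
\begin{itemize}
\item[(N1)] the diffeomorphism is not hyperbolic,
\item[(N2)] it has a heterodimensional cycle,
\item[(N3)] it has a nonhyperbolic ergodic measure.
\end{itemize}
Both (N2) and (N3) imply (N1). In the absence of homoclinic tangencies, a conjecture of Palis \cite{Pal00} predicts that (N2) is dense wherever (N1) holds robustly. The ergodic counterpart is due to D\'iaz and Gorodetski \cite{DG09}. They conjectured that, \emph{for every $r\ge1$, the space of $C^r$ diffeomorphisms has an open and dense subset in which every map is hyperbolic or satisfies} (N3).

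The progress on this conjecture has taken place in the $C^1$ topology. It concerns generic maps \cite{DG09,CCGWY19} or maps that already have a robust cycle \cite{BBD16}. These results depend on Franks' lemma and on the $C^1$ connecting lemmas, which have no known general analogue for $r\ge2$. Even for $r=1$, a generic statement does not give an open and dense one, because (N3) is not an open property.

Let $M$ be a closed connected manifold. Denote by $\PH^r_+(M)$ the set of $C^r$ diffeomorphisms $f$ with a partially hyperbolic splitting $TM=E^\rss\oplus E^\rc\oplus E^\ruu$ into nontrivial bundles, where $E^\rc$ is one-dimensional and has an orientation preserved by $Df$. This is an open set of diffeomorphisms. Put
\[
\varphi^\rc=\log\|D^\rc f\|,\quad\text{where } D^\rc f=Df|_{E^\rc},\qquad
\chi^\rc(\nu)=\int\varphi^\rc\,d\nu .
\]
An ergodic measure $\nu$ is nonhyperbolic exactly when $\chi^\rc(\nu)=0$.

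\begin{Mthm}
For every $1\le r\le\infty$ there is a $C^r$-open and dense subset of $\PH^r_+(M)$ in which every diffeomorphism is either hyperbolic or has a nonhyperbolic ergodic measure.
\end{Mthm}

To our knowledge, this is new for every $r$, including $r=1$. It follows from Theorems~\ref{thA}, \ref{thB}, and \ref{thC} in Section~\ref{s.results}. The first two produce heterodimensional cycles, and the third turns a cycle into robust nonhyperbolic measures.

Our last step is a variant of the concatenation method of D\'iaz, Gelfert, and Zhang \cite{DGZ24}. They assume minimal strong foliations and two blender-horseshoes, and measure the set of points with zero center exponent. Here no such structure is given. The main difficulty is to create enough of it by $C^r$-small perturbations of a map about which almost nothing is known.

\section{Statement of results and context}\label{s.results}

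Section~\ref{ss.context} fixes the terminology and Section~\ref{ss.results} states the results. Section~\ref{ss.idea} explains the method. Section~\ref{ss.earlier} discusses examples and earlier work, and Section~\ref{ss.org} outlines the remaining sections.

\subsection{Context}\label{ss.context}

We use an adapted metric \cite{Gou07}, so that at every point
\[
\|Df|_{E^\rss}\|<\min\{1,\|D^\rc f\|\}\le\max\{1,\|D^\rc f\|\}<\|(Df|_{E^\ruu})^{-1}\|^{-1}.
\]
The splitting depends continuously on $f$ in the $C^1$ topology. The strong bundles are tangent to invariant foliations $\cW^\rss$ and $\cW^\ruu$. A \emph{center curve} is a $C^1$ curve tangent to $E^\rc$. Such curves exist through every point, though they need not form a foliation. We write $S_n\varphi=\sum_{j=0}^{n-1}\varphi\circ f^j$.

A \emph{saddle} is a hyperbolic periodic point. It is of \emph{contracting} or \emph{expanding type} according to the sign of its center exponent. We write $W^\rs(p)$ and $W^\ru(p)$ for the invariant manifolds of its whole orbit. Let $p$ be of contracting type and $q$ of expanding type. They form a \emph{heterodimensional cycle} if
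\[
W^\ru(q)\cap W^\rs(p)\ne\emptyset\quad\text{and}\quad W^\ru(p)\cap W^\rs(q)\ne\emptyset .
\]
The first intersection is always transverse, as the two manifolds are tangent to $E^\rc\oplus E^\ruu$ and $E^\rss\oplus E^\rc$. It therefore persists under perturbations.

\begin{remark}[Standard facts]\label{r.facts}
Any two points of a chain recurrence class are joined by arbitrarily fine pseudo-orbits contained in the class. A diffeomorphism is hyperbolic if and only if each of its chain recurrence classes is hyperbolic, and this property is $C^1$-open. If all ergodic measures on a compact invariant set have $\chi^\rc>0$, then $E^\rc$ is uniformly expanded there and the set is hyperbolic. The same holds with $\chi^\rc<0$ and contraction.
\end{remark}

\subsection{Results}\label{ss.results}

The first result is a connecting lemma for pseudo-orbits. Call a $C^\infty$ vector field $X$ \emph{positive} if its component along $E^\rc$ is everywhere nonzero and positively oriented. Positive fields exist, since $E^\rc$ is oriented. Let $X^t$ be the flow of $X$. The maps $f_t=X^t\circ f$ tend to $f$ in the $C^r$ topology as $t\to0$ whenever $f$ is $C^r$. We write $p_t$ for the continuation of a saddle $p$.

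\begin{maintheorem}[Connecting saddles]\label{thA}
Let $f\in\PH^1_+(M)$, let $X$ be positive, and let $p$ and $q$ be saddles of contracting and expanding type, respectively. There are $C,\e_0>0$ such that, if $\e<\e_0$ and there is an $\e$-pseudo-orbit from $p$ to $q$, then
\[
W^\ru(p_t)\cap W^\rs(q_t)\neq\emptyset\quad\text{for some } |t|\le C\e .
\]
\end{maintheorem}

The next result proves the conjecture of Palis at those maps for which (N3) fails.

\begin{maintheorem}[Creation of cycles]\label{thB}
Let $1\le r\le\infty$ and $f\in\PH^r_+(M)$. Assume that $f$ is not hyperbolic and that all its ergodic measures are hyperbolic. Then every $C^r$-neighborhood of $f$ contains a diffeomorphism with a heterodimensional cycle.
\end{maintheorem}

\begin{maintheorem}[Neutral sets near cycles]\label{thC}
Let $1\le r\le\infty$ and let $f\in\PH^r_+(M)$ have a heterodimensional cycle. Then every $C^r$-neighborhood of $f$ contains a $C^\infty$ diffeomorphism with a $C^1$-neighborhood $\mathcal V$ such that every $C^2$ diffeomorphism $g\in\mathcal V$ has a compact invariant set $K$ satisfying
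\[
h_{\rm top}(g,K)>0\qquad\text{and}\qquad\sup_{x\in K,\ n\in\bZ}\big|\log\|D^\rc g^n(x)\|\big|<\infty .
\]
In particular, $g$ has a nonhyperbolic ergodic measure with positive entropy.
\end{maintheorem}

Aoki \cite{Aok92} and Hayashi \cite{Hay92} proved that a diffeomorphism is hyperbolic if all $C^1$-nearby maps have only hyperbolic periodic orbits. We obtain a $C^r$ version, with ergodic measures in place of periodic orbits.

\begin{maincorollary}\label{corD}
Let $1\le r\le\infty$. A map $f\in\PH^r_+(M)$ is hyperbolic if and only if all diffeomorphisms $C^r$-close to it have only hyperbolic ergodic measures.
\end{maincorollary}

\begin{remark}[What is not proved]
The orientation is essential in our proof of Theorem~\ref{thA}, and we do not know how to remove it for $r\ge2$. We also do not prove the conjecture of Palis in $\PH^r_+(M)$. There might be an open set without cycles in which every map has a nonhyperbolic ergodic measure. For this reason the Main Theorem makes no claim about entropy.
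\end{remark}

\subsection{Concatenation with a parameter and with a blender}\label{ss.idea}

The method of \cite{DGZ24} rests on the fact that joining two orbit pieces is a one-dimensional problem. The strong directions can always be adjusted, so only the position along a center curve has to be matched. In \cite{DGZ24}, center curves are thickened by strong leaves into strips. Minimality carries the strips to a blender, and the blender makes them intersect. Repeating this, with several choices at each step, gives a set with zero exponent and large entropy.

Our proof has three stages; the first uses such strips, and the third a similar concatenation. Suppose that $f$ is not hyperbolic, but that all its ergodic measures are. First, without perturbing, we find saddles $q$ and $p$ in one chain recurrence class such that $W^\ru(q)$ crosses a strip contained in $W^\rs(p)$.

Second, we must return from $p$ to $q$. Minimality is not available, and we only have pseudo-orbits. We join their pieces by shrinking all the jumps at once. The strong directions again adjust themselves, and one scalar equation is left along the center. The parameter $t$ solves it, because its contributions at different times all have the same sign.

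Third, we unfold the resulting cycle into a blender. It carries a family of strong unstable disks from which the center can be either expanded or contracted at will. We concatenate such pieces so that the center derivative stays bounded, and leave some choices free to obtain entropy.

\subsection{The set $\PH^r_+(M)$ and earlier work}\label{ss.earlier}

\subsubsection{Examples}
The set $\PH^r_+(M)$ contains all perturbations of time-one maps of Anosov flows, transitive or not. It contains the partially hyperbolic skew products over Anosov maps with orientation-preserving circle fibers. It also contains the derived from Anosov maps and the dynamically incoherent maps of \cite{BGHP20}, whenever they preserve a center orientation.

\subsubsection{Nonhyperbolic measures}
Robust nonhyperbolic ergodic measures were discovered in \cite{GIKN05,KN07}. For $C^1$-generic maps, they exist in every homoclinic class containing saddles of different indices \cite{DG09}, and more generally in every nonhyperbolic homoclinic class \cite{CCGWY19}. Bochi, Bonatti, and D\'iaz \cite{BBD16} obtained them $C^1$-open and densely among maps with a robust cycle. The family of disks in Proposition~\ref{p.blender} is a variant of their flip-flop families, and the alternation of signs in Section~\ref{s.concat} goes back to them.

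Recently, Crovisier and Potrie \cite{CP26} showed that, $C^1$-open and densely, a partially hyperbolic map with one-dimensional center has a trapping region, is Anosov, or has minimal strong foliations. They leave the $C^r$ case as a question. The Main Theorem also covers maps with trapping regions.

\subsubsection{Perturbations in the $C^r$ topology}
Pushing along a positive vector field is the idea behind the $C^r$ closing lemma of Gan and Shi \cite{GS22}. Shi and Wang \cite{SW24} extended it to pseudo-orbits of dynamically coherent, plaque expansive maps that preserve a center orientation. Theorem~\ref{thA} does not need coherence or plaque expansivity.

Cycles are known to generate blenders and robust cycles, by \cite{BD08} for $r=1$ and by Li and Turaev \cite{LT24} for every $r$. In Section~\ref{s.blender} we use the arithmetic mechanism of \cite{LT24}. We give a full proof because we need expansion and contraction on the same family of disks.

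\subsection{Organization of the paper}\label{ss.org}

Section~\ref{s.strips} provides the transverse half of a cycle. Section~\ref{s.pseudo} proves Theorems~\ref{thA} and \ref{thB}. Section~\ref{s.blender} constructs the blender, and Section~\ref{s.concat} deduces Theorem~\ref{thC}. The Main Theorem and Corollary~\ref{corD} are proved in Section~\ref{s.end}. Appendix~\ref{app} contains a lemma on interval maps.

\section{Saddles and strips in nonhyperbolic classes}\label{s.strips}

In this section $f\in\PH^1_+(M)$ is not perturbed. Our goal is the following.

\begin{proposition}[Transverse connection]\label{p.transverse}
Let $\cC$ be a nonhyperbolic chain recurrence class all of whose ergodic measures are hyperbolic. Then $\cC$ contains a saddle $q$ of expanding type and a saddle $p$ of contracting type such that $W^\ru(q)\cap W^\rs(p)\ne\emptyset$.
\end{proposition}

We use the following $C^1$ version of Katok's closing lemma.

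\begin{theorem}[{\cite[Proposition 1.4]{Cro11}}]\label{t.katok}
Let $\nu$ be a hyperbolic ergodic measure of a $C^1$ diffeomorphism whose splitting into stable and unstable Oseledets spaces is dominated. Then there are pairwise homoclinically related hyperbolic periodic orbits $O_n$, with the same index as $\nu$, that converge to $\supp\nu$ in the Hausdorff topology and whose invariant probability measures converge to $\nu$.
\end{theorem}

This applies to every ergodic $\nu$ with $\chi^\rc(\nu)\neq0$. The orbits $O_n$ lie in a single chain recurrence class. Since classes are closed, it is the class containing $\supp\nu$.

\begin{lemma}[Stable strips]\label{l.strip}
Let $\nu$ be an ergodic measure on a chain recurrence class $\cC$ with $\chi=\chi^\rc(\nu)<0$. There are a saddle $p\in\cC$ of contracting type and an open set $U$ meeting $\supp\nu$ such that every leaf of $\cW^\ruu$ that meets $U$ also meets $W^\rs(p)$.
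\end{lemma}

\begin{proof}
For large $n$ the average of $\varphi^\rc$ on $O_n$ is less than $\chi/2$. Follow $O_n$ up to a time that maximizes $S_j\varphi^\rc-j\chi/2$. We reach a point $p_n\in O_n$ with $S_j\varphi^\rc(p_n)\le j\chi/2$ for all $j\ge0$.

Choose a small $\rho>0$ such that $\varphi^\rc$ varies by less than $|\chi|/4$ between points at distance at most $\rho$. Let $\zeta_n$ be a center curve of length $\rho$ with midpoint $p_n$. By induction, $f^j(\zeta_n)$ has length at most $\rho e^{j\chi/4}$. Hence the \emph{strip} formed by the strong stable disks of radius $\rho$ through the points of $\zeta_n$ lies in $W^\rs(p_n)$. This strip is a $C^1$ disk tangent to $E^\rss\oplus E^\rc$, and its inner radius at $p_n$ is bounded below independently of $n$ (see \cite[Proposition 3.4]{BBI04}).

By uniform transversality, there is $\delta>0$, independent of $n$, such that every strong unstable leaf passing within $\delta$ of $p_n$ meets the strip. Take $p=p_n$ with $n$ large, and let $U$ be the $\delta$-ball around $p$.
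\end{proof}

\begin{lemma}\label{l.downstream}
Let $q$ be a saddle of expanding type in a chain recurrence class $\cC$, and let $Y=\overline{W^\ru(q)}$. If $\Lambda=Y\cap\cC$ is hyperbolic, then $\Lambda=\cC$.
\end{lemma}

\begin{proof}
By the shadowing lemma \cite[Section 18.1]{KH95}, $\Lambda$ has a neighborhood $V$ with the following property: for every $\eta>0$, all sufficiently fine pseudo-orbits in $V$ are $\eta$-shadowed by orbits. Let $\delta>0$ be small and let $N_\delta$ be the $\delta$-neighborhood of $\Lambda$. We may assume that $V$ contains $N_\delta$ and the $\delta$-neighborhood of $f(N_\delta)$. Choose $\eta>0$ such that
\begin{itemize}
\item every point of $\cC$ within $\eta$ of $Y$ belongs to $N_\delta$,
\item every point whose past orbit stays within $\eta$ of the orbit of $q$ lies in $W^\ru(q)$.
\end{itemize}
The first condition can be met by compactness. Let $\e<\delta$ be the corresponding shadowing constant.

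Given $x\in\cC$, take an $\e$-pseudo-orbit $x_0=q,\dots,x_n=x$ in $\cC$, and put $x_j=f^j(q)$ for $j<0$. We show by induction that $x_j\in N_\delta$. If this holds up to $j$, then $(x_i)_{i\le j+1}$ lies in $V$ and is $\eta$-shadowed by an orbit. This orbit is contained in $W^\ru(q)$. Thus $x_{j+1}\in\cC$ is within $\eta$ of $Y$, and so $x_{j+1}\in N_\delta$. Therefore $\cC\subset N_\delta$ for every small $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.transverse}]
By Remark~\ref{r.facts}, $\cC$ carries an ergodic measure with $\chi^\rc\ge0$, and by hypothesis the inequality is strict. Theorem~\ref{t.katok} gives a saddle $q\in\cC$ of expanding type. By Lemma~\ref{l.downstream}, the set $\overline{W^\ru(q)}\cap\cC$ is not hyperbolic. Hence it carries an ergodic measure $\nu$ with $\chi^\rc(\nu)\le0$, and again the inequality is strict. Take $p$ and $U$ from Lemma~\ref{l.strip}. The manifold $W^\ru(q)$ meets $U$ and is a union of strong unstable leaves. So it meets $W^\rs(p)$.
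\end{proof}

\section{Concatenation along pseudo-orbits: Proofs of Theorems~\ref{thA} and \ref{thB}}\label{s.pseudo}

Throughout this section, $f$, $X$, $p$, and $q$ are as in Theorem~\ref{thA}. The letter $C$ denotes constants that may depend on these data, but not on the pseudo-orbit, its length, or $\e$.

\subsection{A homotopy that removes the jumps}

Let $x_0=p,\dots,x_n=q$ be an $\e$-pseudo-orbit. Extend it by $x_j=f^j(p)$ for $j<0$ and by $x_j=f^{j-n}(q)$ for $j>n$. For $0\le j<n$ choose a smooth vector field $Y_j$, with $\|Y_j\|_{C^1}\le C\e$, whose time-one map sends $f(x_j)$ to $x_{j+1}$. A constant field in a chart of fixed size, multiplied by a bump function, will do. For the other $j$ put $Y_j=0$. Define
\[
F_j^{\tau,t}=X^t\circ Y_j^{1-\tau}\circ f,
\]
where $Y_j^{1-\tau}$ is the time-$(1-\tau)$ map of $Y_j$.

Fix a small $\rho>0$ and assume $C\e<\rho$. For $\tau\in[0,1]$ and $|t|<\rho$, a \emph{solution at $(\tau,t)$} is a sequence $(y_j)_{j\in\bZ}$ in $M$ such that
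\[
y_{j+1}=F^{\tau,t}_j(y_j)\ \text{ for all } j,\qquad \sup\{d(y_j,x_j)\colon j\le0\text{ or }j\ge n\}<\rho .
\]
No condition is imposed on the position of $y_j$ for $0<j<n$. The sequence $(x_j)$ is a solution at $(0,0)$. A solution at $(1,t)$ is an orbit of $f_t$. If $\rho$ is small, this orbit lies in $W^\ru(p_t)\cap W^\rs(q_t)$.

\subsection{The linearized equation}

Given a solution, let $A_j=DF_j^{\tau,t}(y_j)$.

\begin{lemma}\label{l.linear}
If $\rho$ is small, then for every bounded sequence $b_j\in T_{y_j}M$ there are a unique $t'\in\bR$ and a unique bounded sequence $v_j\in T_{y_j}M$ such that
\begin{equation}\label{e.linear}
v_{j+1}=A_jv_j+t'X(y_{j+1})+b_{j+1},\qquad j\in\bZ .
\end{equation}
With $\|b\|=\sup_j\|b_j\|$, they satisfy
\[
|t'|\le C\|b\|,\qquad \|v_j\|\le C\|b\|\ \text{ for $j\le0$ and $j\ge n$},\qquad \sup_j\|v_j\|\le C_n\|b\|,
\]
where $C_n$ depends in addition only on $n$.
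\end{lemma}

\begin{proof}
All the maps $F_j^{\tau,t}$ are $C^1$-close to $f$, so they preserve its narrow cone fields. Hence the sequence $(A_j)$ has an invariant splitting $E_j^\rs\oplus E_j^\rc\oplus E_j^\ru$, uniformly close to the splitting of $f$ at $y_j$. The first space is uniformly contracted and the last one is uniformly expanded.

Given $t'$, the components of \eqref{e.linear} along $E_j^\rs$ and $E_j^\ru$ have unique bounded solutions. They are given by geometric series and are bounded by $C(|t'|+\|b\|)$.

Now consider the center. Let $e_j$ be the unit vector of $E_j^\rc$ that is close to the positive unit vector of $E^\rc(y_j)$. Since $Df$ preserves the orientation, $A_je_j=a_je_{j+1}$ with $a_j>0$ close to $\|D^\rc f(y_j)\|$. Define positive weights by $w_0=1$ and $w_{j+1}=w_j/a_j$. The sequence $(y_j)$ follows the orbit of $p$ for $j\le0$ and the orbit of $q$ for $j\ge n$. So there is a uniform $\sigma<1$ such that
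\begin{equation}\label{e.weights}
w_i/w_j\le C\sigma^{|i-j|}\qquad\text{whenever } i\le j\le0\ \text{ or }\ n\le j\le i .
\end{equation}
In particular $\sum_j w_j<\infty$.

Let $v_j^\rc$, $X_j^\rc$, and $b_j^\rc$ be the coordinates of $v_j$, $X(y_j)$, and $b_j$ along $e_j$. The center component of \eqref{e.linear} reads
\[
w_{j+1}v^\rc_{j+1}-w_jv^\rc_j=w_{j+1}\big(t'X^\rc_{j+1}+b^\rc_{j+1}\big).
\]
For a bounded solution, $w_jv_j^\rc\to0$ as $j\to\pm\infty$. This forces
\[
t'=-\frac{\sum_jw_jb_j^\rc}{\sum_jw_jX_j^\rc},\qquad
v_j^\rc=\sum_{i\le j}\frac{w_i}{w_j}\big(t'X_i^\rc+b_i^\rc\big)=-\sum_{i>j}\frac{w_i}{w_j}\big(t'X_i^\rc+b_i^\rc\big).
\]
Conversely, these formulas solve the equation. Since $X_j^\rc\ge C^{-1}$ and all the weights are positive, $|t'|\le C\|b\|$. By \eqref{e.weights}, the first expression bounds $v_j^\rc$ for $j\le0$, and the second bounds it for $j\ge n$. For $0<j<n$, iterate \eqref{e.linear} starting from $v_0$.
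\end{proof}

\subsection{Proof of Theorem~\ref{thA}}

Use exponential charts centered at the points of a given solution. The equations $y_{j+1}=F^{\tau,t}_j(y_j)$ then describe the zero set of a map $\bR^2\times\ell^\infty\to\ell^\infty$. This map is $C^1$, because the maps $(\tau,t,y)\mapsto F_j^{\tau,t}(y)$ form a finite family of $C^1$ maps. By Lemma~\ref{l.linear}, its derivative with respect to $t$ and the sequence is an isomorphism. By the implicit function theorem, every solution continues in a locally unique way to a $C^1$ curve $\tau\mapsto(t(\tau),(y_j(\tau))_j)$.

The velocity of this curve solves \eqref{e.linear} with $b_{j+1}=\partial_\tau F_j^{\tau,t}(y_j)$, and $\|b\|\le C\e$. Therefore
\[
|\dot t|\le C\e,\qquad \|\dot y_j\|\le C\e\ \text{ for $j\le0$ and $j\ge n$},\qquad \sup_j\|\dot y_j\|\le C_n\e .
\]
Start from the solution $(x_j)$ at $(0,0)$, and choose $\e_0$ with $C\e_0<\rho/2$. Along the curve, $|t|$ stays below $\rho/2$, and so do the distances $d(y_j,x_j)$ for $j\le0$ and $j\ge n$. By the last bound, the curve has a limit at the end of any interval of existence contained in $[0,1]$. This limit is again a solution. Hence the curve reaches $\tau=1$, with $|t(1)|\le C\e$. \qed

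\subsection{Proof of Theorem~\ref{thB}}

By Remark~\ref{r.facts}, $f$ has a nonhyperbolic chain recurrence class. Let $p$ and $q$ be the saddles in it given by Proposition~\ref{p.transverse}. By transversality, $W^\ru(q_t)\cap W^\rs(p_t)\ne\emptyset$ for all small $t$. There are arbitrarily fine pseudo-orbits from $p$ to $q$. So Theorem~\ref{thA} gives arbitrarily small $t$ with $W^\ru(p_t)\cap W^\rs(q_t)\neq\emptyset$. \qed

\begin{remark}
Proposition~\ref{p.transverse} does not use the orientation. It does use that all measures are hyperbolic. Without it, we would have to create both connections, and creating the first could destroy the pseudo-orbits needed for the second.
\end{remark}

\section{Blenders from heterodimensional cycles}\label{s.blender}

In this section we prove the following proposition. In it, the function $\varphi^\rc$ and the Birkhoff sums refer to $g$.

\begin{proposition}[Disks with two choices]\label{p.blender}
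Let $f\in\PH_+^r(M)$ have a heterodimensional cycle. Possibly after replacing $f$ by $f^{-1}$, every $C^r$-neighborhood of $f$ contains a $C^\infty$ diffeomorphism with a $C^1$-neighborhood $\mathcal V$ as follows. For every $g\in\mathcal V$ there are $N_0\ge1$ and a nonempty family $\fD$ of compact strong unstable disks with bounded intrinsic diameters. Every $D\in\fD$ contains compact disks $D^+$ and $D^-$ such that, for some $1\le N^\pm\le N_0$,
\[
g^{N^\pm}(D^\pm)\in\fD\qquad\text{and}\qquad \pm S_{N^\pm}\varphi^\rc\ge1\ \text{ on } D^\pm .
\]
\end{proposition}

We put the cycle in normal form in Section~\ref{ss.normal}, compute the limits of the return maps in Section~\ref{ss.return}, and conclude in Section~\ref{ss.disks}.

\subsection{Preparation of the cycle}\label{ss.normal}

Let $\Gamma$ be the union of the orbits of $p$, $q$, a point $z\in W^\ru(p)\cap W^\rs(q)$, and a point $w\in W^\ru(q)\cap W^\rs(p)$. It is compact, and the iterates of $z$ and $w$ are isolated in it. A \emph{local translation} at such an iterate is a diffeomorphism supported in a fixed ball that meets $\Gamma$ only at that point, and equal near the point to a translation in a chart. We choose it to tend to the identity in the $C^\infty$ topology as the translation vector tends to zero.

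\subsubsection{Linear coordinates}
Approximate $f$ by a $C^\infty$ diffeomorphism such that the eigenvalues at $p$ are nonresonant, and so are those at $q$. We also require that the center eigenvalues $0<\lambda<1<\gamma$ of $p$ and $q$ satisfy
\begin{equation}\label{e.irrational}
\log\lambda/\log\gamma\notin\mathbb Q .
\end{equation}
The transverse connection persists. The other one is restored by composing with a small local translation at $z$, because compact parts of invariant manifolds vary continuously. We still call the resulting map $f$.

By Sternberg's theorem \cite{Ste58}, there are $C^\infty$ charts $(s,c,u)$ at $p$ and at $q$ in which the first return maps are linear:
\[
L_p(s,c,u)=(\Sigma_ps,\lambda c,U_pu),\qquad L_q(s,c,u)=(\Sigma_qs,\gamma c,U_qu).
\]
The domains are products of balls for norms in which
\begin{equation}\label{e.domination}
\|\Sigma_p\|<\lambda,\qquad\|U_p^{-1}\|<1,\qquad\|\Sigma_q\|<1,\qquad\|U_q^{-1}\|<\gamma^{-1}.
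\end{equation}
We orient both $c$-axes positively.

Along the local unstable manifolds of $p$ and $q$, the bundle $E^\ruu$ is the $u$-plane and $E^\rc\oplus E^\ruu$ is the $(c,u)$-plane. Along the local stable manifolds, $E^\rss$ is the $s$-plane and $E^\rss\oplus E^\rc$ is the $(s,c)$-plane. So on these four connected sets the $c$-component of a positive center vector never vanishes, and hence is positive.

\subsubsection{Transitions}
An iterate $T_1$ of $f$ sends a point $z^-=(0,0,u^-)$ of the orbit of $z$, in the chart at $p$, to a point $z^+=(s^+,0,0)$ in the chart at $q$. An iterate $T_2$ sends a point $w^-=(0,x_0,u_0)$ of the orbit of $w$, in the chart at $q$, to a point $w^+$ with $u=0$ in the chart at $p$.

Write $T_i(s,c,u)=(\bar s,\bar c,\bar u)$. At $z^-$ and $w^-$, the derivative maps the $u$-plane to a plane transverse to the $(s,c)$-plane. So near these points we can solve for $u$ and obtain the \emph{cross forms}
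\[
\bar s=\sigma_i(s,c,\bar u),\qquad\bar c=\kappa_i(s,c,\bar u),\qquad u=\upsilon_i(s,c,\bar u).
\]
At these points, a tangent vector with $\delta s=0$ and $\delta\bar u=0$ belongs to $E^\rc$. Thus $\partial_c\kappa_i>0$ there. Put
\[
a_1=\partial_c\kappa_1(0,0,0)>0,\qquad\phi(x)=\kappa_2(0,x,0),
\]
and note that $\kappa_1(0,0,0)=0$ and $\phi'>0$.

Moving $w$ along the curve $W^\ru(q)\cap W^\rs(p)$, we may assume that $x_0\ne0$ and $\phi(x_0)\neq0$. Define
\[
\alpha=x_0\,\phi'(x_0)/\phi(x_0)\ne0 .
\]
This number is unchanged if we move $w^\pm$ along their orbit, so it survives a shrinking of the charts. A local translation at $w^+$ in the $c$-direction adds a constant to $\phi$. Hence we may assume that $\alpha\notin Z\cup\{1\}$, where $Z$ is the countable set of Lemma~\ref{l.interval}.

Replacing $f$ by $f^{-1}$ replaces $\phi$ by $\phi^{-1}$ and $\alpha$ by $1/\alpha$. We do so if $0<\alpha<1$. Reversing the orientation of $E^\rc$, we can make $x_0$ positive without changing $\alpha$. Thus
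\begin{equation}\label{e.alpha}
x_0>0,\qquad\text{and either }\ \alpha>1\ \text{ or }\ \alpha\in(-\infty,0)\setminus Z .
\end{equation}

Fix a small closed ball $B^\ru$ centered at $u_0$. Then fix a compact interval $J$ around $x_0$ and $\e_1>0$ so small that $\upsilon_2(s,x,0)\in\interior B^\ru$ for all $|s|\le\e_1$ and $x\in J$.

\subsection{Limits of the return maps}\label{ss.return}

Let $y\in\bR$, $\theta>0$, and $I\subset\interior J$ be provided by Lemma~\ref{l.interval} for the maps
\begin{equation}\label{e.G}
G_{a,b}(x)=\gamma^b\big(y+\theta\lambda^a\phi(x)\big),\qquad a,b\in\bZ .
\end{equation}
By \eqref{e.irrational}, there are integers $k_n,l_n\to\infty$ with $a_1\lambda^{k_n}\gamma^{l_n}\to\theta$. Let $f_n$ be $f$ followed by the local translation at $z^+$ by $(0,\mu_n,0)$, where $\mu_n=\gamma^{-l_n}y$. Then $f_n\to f$ in the $C^\infty$ topology.

Fix $a,b$ and put $k=k_n+a$, $l=l_n+b$. Consider the return map
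\[
R_n=L_q^l\circ\big(T_1+(0,\mu_n,0)\big)\circ L_p^k\circ T_2 .
\]
The orbits with this itinerary that start and end near $w^-$ remain close to $\Gamma$. So they meet the support of the translation only at the end of $T_1$, and on them $R_n$ is an iterate $f_n^N$. Let $\Omega=\{|s|\le\e_1\}\times J\times B^\ru$.

\begin{lemma}\label{l.limit}
For large $n$ there is a smooth map $(\mathsf S_n,\mathsf X_n,\mathsf U_n)$ on $\Omega$ such that
\[
f_n^N\big(s,x,\mathsf U_n(s,x,u')\big)=\big(\mathsf S_n(s,x,u'),\mathsf X_n(s,x,u'),u'\big)
\]
whenever $\mathsf X_n(s,x,u')\in J$. In the $C^1$ topology on $\Omega$,
\[
\mathsf S_n\to0,\qquad\mathsf X_n\to\gamma^b\big(y+\theta\lambda^a\kappa_2(s,x,0)\big),\qquad\mathsf U_n\to\upsilon_2(s,x,0).
\]
\end{lemma}

\begin{proof}
Let $\bar u$ denote the $u$-coordinate after $T_2$, and set
\[
\xi=\big(\Sigma_p^k\,\sigma_2(s,x,\bar u),\ \lambda^k\kappa_2(s,x,\bar u),\ U_q^{-l}u'\big).
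\]
The orbit follows the itinerary and ends with $u$-coordinate $u'$ when $\bar u=U_p^{-k}\upsilon_1(\xi)$. The right-hand side tends to zero in the $C^1$ topology as a function of $(s,x,u',\bar u)$. By the contraction principle, the equation has a smooth solution $\bar u(s,x,u')$, which tends to zero in the $C^1$ topology. Then
\[
\mathsf S_n=\Sigma_q^l\sigma_1(\xi),\qquad\mathsf X_n=\gamma^by+\gamma^l\kappa_1(\xi),\qquad\mathsf U_n=\upsilon_2(s,x,\bar u).
\]
The limits of $\mathsf S_n$ and $\mathsf U_n$ follow. Since $\gamma^l\lambda^k$ is bounded, \eqref{e.domination} gives $\gamma^l\|\Sigma_p^k\|\to0$ and $\gamma^l\|U_q^{-l}\|\to0$. Therefore
\[
\gamma^l\xi\to\big(0,\ a_1^{-1}\theta\gamma^b\lambda^a\kappa_2(s,x,0),\ 0\big)
\]
in the $C^1$ topology. As $\kappa_1(0)=0$ and $\partial_c\kappa_1(0)=a_1$, the limit of $\mathsf X_n$ follows.
\end{proof}

Differentiating the identity in the lemma with respect to $u'$ shows that the $uu$-block of $Df_n^N$ is invertible. So, for fixed $n$, every $g$ that is $C^1$-close to $f_n$ has a $C^1$-close cross form on any compact subset of $\Omega$ where $\mathsf X_n\in\interior J$.

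\subsection{Proof of Proposition~\ref{p.blender}}\label{ss.disks}

Let $g$ be $C^1$-close to $f$. A \emph{plaque} is a piece of a strong unstable leaf of $g$ that is a graph over $B^\ru$ in the chart at $q$. Let $\fD_\e(x)$ be the set of plaques through the points $(s,x,u_0)$ with $|s|\le\e$. For $g=f$ and $s=0$, the plaque is $\{(0,x)\}\times B^\ru$. By continuity of $E^\ruu$, there is a plaque through each such point, and it is $C^1$-close to $\{(0,x)\}\times B^\ru$ when $\e$ is small and $g$ is close to $f$.

Near $\{0\}\times J\times B^\ru$, let $\beta$ be the $c$-component of the positive unit center vector of $g$. There is $C_0$, independent of $g$, with $|\log\beta|\le C_0$.

\begin{claim}\label{c.return}
Let $J'\subset\interior J$ be compact with $G_{a,b}(J')\subset\interior J$, and let $\eta>0$. Take $\e$ small, then $n$ large, and then $g$ sufficiently $C^1$-close to $f_n$. For every $x\in J'$, every $D\in\fD_\e(x)$ contains a compact disk $D'$ such that $g^N(D')\in\fD_\e(x')$ for some $x'$ with $|x'-G_{a,b}(x)|<\eta$, and
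\[
\Big|S_N\varphi^\rc+\log\beta\circ g^N-\log\beta-\log G_{a,b}'(x)\Big|<\eta\quad\text{on } D' .
\]
\end{claim}

\begin{proof}
Let $(\mathsf S,\mathsf X,\mathsf U)$ be the cross form of $g^N$, and let $D$ be the graph of $u\mapsto(s(u),x(u))$. For $u'\in B^\ru$, the map $u\mapsto\mathsf U(s(u),x(u),u')$ sends $B^\ru$ into itself. It is a contraction, since $D$ has small slope. Its fixed points, as $u'$ varies, define a compact disk $D'\subset D$ whose image is a graph over $B^\ru$. This image lies in a strong unstable leaf, so it is a plaque. By Lemma~\ref{l.limit}, it belongs to $\fD_\e(x')$ with $x'$ close to $G_{a,b}(x)$.

Let $(\delta s,\delta x,\delta u)$ be a center vector at a point of $D'$, and let $(\delta s',\delta x',\delta u')$ be its image. Both base points are close to the local unstable manifold of $q$. Hence $|\delta s|/|\delta x|$ is small and $|\delta u'|/|\delta x'|$ is uniformly bounded. We have
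\[
\delta x'=\partial_s\mathsf X\,\delta s+\partial_x\mathsf X\,\delta x+\partial_{u'}\mathsf X\,\delta u' .
\]
By Lemma~\ref{l.limit}, $\partial_s\mathsf X$ is bounded, $\partial_x\mathsf X$ is close to $G'_{a,b}(x)$, and $\partial_{u'}\mathsf X$ is small. So $\delta x'/\delta x$ is close to $G_{a,b}'(x)$. Finally, $\delta x'/\delta x=\|D^\rc g^N\|\,(\beta\circ g^N)/\beta$.
\end{proof}

By Lemma~\ref{l.interval} and compactness, the derivatives of the words $h^\pm$ in that lemma can be taken uniformly away from $1$. Compose several words of the same sign and use compactness again. We obtain a cover of $I$ by finitely many compact intervals $I_i$, and words $h_i^\pm$ admissible on $I_i$, such that
\[
h_i^\pm(I_i)\subset\interior I\qquad\text{and}\qquad\pm\log(h_i^\pm)'\ge2C_0+2\ \text{ on } I_i .
\]
Only finitely many maps $G_{a,b}$ occur. We may therefore apply Claim~\ref{c.return} successively along each word, with common choices of $\eta$, $\e$, and $n$. The terms $\log\beta$ telescope.

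If $\eta$ is small, we conclude the following for $x\in I_i$. Every plaque in $\fD_\e(x)$ contains disks $D^\pm$ that are mapped, by iterates of bounded order, onto plaques in $\fD=\bigcup_{x\in I}\fD_\e(x)$. The corresponding Birkhoff sums satisfy $\pm S_{N^\pm}\varphi^\rc\ge1$ on $D^\pm$. This holds for all $g$ in a $C^1$-neighborhood $\mathcal V$ of $f_n$, and $n$ can be arbitrarily large. \qed

\section{Concatenation and outbranching: Proof of Theorem~\ref{thC}}\label{s.concat}

The conclusion of Theorem~\ref{thC} is invariant under inversion. So it suffices to consider a $C^2$ diffeomorphism $g$ in the set $\mathcal V$ of Proposition~\ref{p.blender}. The center bundle of $g$ is H\"older continuous \cite{Pes04}, and hence so is $\varphi^\rc$. Fix an integer $L\ge N_0\max|\varphi^\rc|$.

\subsection{Concatenation}

Fix $D_0\in\fD$ and put $t_0=0$. Suppose that $g^{t_j}(D_j)\in\fD$. A \emph{step} with sign $\pm$ consists in setting
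\[
D_{j+1}=g^{-t_j}\big((g^{t_j}D_j)^\pm\big)\subset D_j,\qquad t_{j+1}=t_j+N^\pm .
\]
On $D_{j+1}$, a plus step increases the Birkhoff sum of $\varphi^\rc$ by an amount in $[1,L]$. A minus step decreases it by such an amount.

The disks of $\fD$ have bounded diameters and are contracted exponentially by $g^{-1}$. By H\"older continuity, there is $\Delta$ such that
\begin{equation}\label{e.osc}
\max_{D_j}S_{t_j}\varphi^\rc-\min_{D_j}S_{t_j}\varphi^\rc\le\Delta
\end{equation}
for all $j$ and all choices of signs.

A \emph{corrective step} is a minus step if $\min_{D_j}S_{t_j}\varphi^\rc>0$, and a plus step otherwise. Put $m=N_0(L+2)$ and $m'=mL+1$. A \emph{stage} consists of $m$ steps with a common sign, chosen freely, followed by $m'$ corrective steps. Each sequence $\omega\in\{+,-\}^{\mathbb N}$ of free signs defines nested compact disks, and hence a point $x_\omega$ in their intersection.

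\begin{claim}\label{c.bounded}
There is $H$ such that $|S_n\varphi^\rc(x_\omega)|\le H$ for all $\omega$ and $n\ge0$.
\end{claim}

\begin{proof}
During a stage, the Birkhoff sum at $x_\omega$ varies by at most $H_0=(m+m')L$. Suppose that it exceeds $\Delta+H_0$ at the beginning of a stage. By \eqref{e.osc}, all corrective steps of this stage are minus steps, so the net change is at most $mL-m'<0$. Likewise, if the sum starts below $-H_0$, all corrective steps are plus steps and the net change is positive. By induction, the sum has absolute value at most $\Delta+2H_0$ at the beginning of every stage. Take $H=\Delta+3H_0$.
\end{proof}

\subsection{Entropy}

Let $\e'>0$ be such that $\varphi^\rc$ varies by less than $2/m$ between points at distance at most $\e'$. A stage lasts at most $T=(m+m')N_0$ iterates.

\begin{claim}\label{c.separated}
If $\omega$ and $\omega'$ differ in one of their first $j$ entries, then $x_\omega$ and $x_{\omega'}$ are $(jT,\e')$-separated.
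\end{claim}

\begin{proof}
The first stage at which the sequences differ begins at the same time $t$ for both points. Say that $\omega$ has the sign plus there. Its $m$ plus steps cover the next $m$ iterates, and these iterates contain at least $m/N_0-1$ complete steps. Hence
\[
S_m\varphi^\rc(g^tx_\omega)\ge m/N_0-1-L=1 .
\]
In the same way, $S_m\varphi^\rc(g^tx_{\omega'})\le-1$. So at some time in $[t,t+m)$ the values of $\varphi^\rc$ differ by at least $2/m$, and $t+m\le jT$.
\end{proof}

Consider the compact, forward invariant set
\[
K^+=\big\{x\colon|S_n\varphi^\rc(g^ix)|\le2H\ \text{ for all } i,n\ge0\big\}.
\]
By Claim~\ref{c.bounded}, it contains every $x_\omega$. By Claim~\ref{c.separated}, its entropy is at least $(\log2)/T$. The invariant set $K=\bigcap_{i\ge0}g^i(K^+)$ carries all invariant measures of $g|_{K^+}$. By the variational principle, it has the same entropy and carries an ergodic measure with positive entropy. On $K$ we have $|\log\|D^\rc g^n\||\le2H$ for all $n\in\bZ$, so this measure has $\chi^\rc=0$. \qed

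\section{Proofs of the Main Theorem and Corollary~\ref{corD}}\label{s.end}

Let $\mathcal H$ be the set of hyperbolic maps in $\PH^r_+(M)$, and let $\mathcal N$ be the set of maps with a nonhyperbolic ergodic measure. The set $\mathcal H\cup\interior\mathcal N$ is open. We show that it meets every nonempty open set $\mathcal U\subset\PH^r_+(M)$.

If $\mathcal U\subset\mathcal N$, there is nothing to prove. Otherwise there is $f\in\mathcal U$ all of whose ergodic measures are hyperbolic. If $f\in\mathcal H$, we are done. If not, Theorem~\ref{thB} gives a diffeomorphism in $\mathcal U$ with a heterodimensional cycle.

For $r\ge2$, Theorem~\ref{thC} now gives a nonempty open subset of $\mathcal U$ contained in $\mathcal N$.

For $r=1$ we use two known results. By \cite{BD08}, a diffeomorphism with a cycle between saddles whose indices differ by one is $C^1$-approximated by diffeomorphisms with robust cycles. By \cite{BBD16}, the diffeomorphisms with a robust cycle contain a $C^1$-open and dense subset whose elements have nonhyperbolic ergodic measures. So $\mathcal U$ meets $\interior\mathcal N$ in this case as well. This proves the Main Theorem.

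For Corollary~\ref{corD}, note that $\mathcal H$ is open and disjoint from $\mathcal N$. Conversely, suppose that $f\notin\mathcal H$ has a neighborhood disjoint from $\mathcal N$. By Theorem~\ref{thB}, this neighborhood contains a map with a cycle. By Theorem~\ref{thC}, it then contains a $C^\infty$ map in $\mathcal N$, a contradiction. \qed

\appendix
\section{The one-dimensional return maps}\label{app}

Fix $0<\lambda<1<\gamma$ satisfying \eqref{e.irrational}. Let $J$ be a compact interval, let $\phi\colon J\to\bR$ be smooth with $\phi'>0$, and let $x_0\in\interior J$ satisfy $\phi_0=\phi(x_0)\neq0$. As before, $\alpha=x_0\phi'(x_0)/\phi_0$. A \emph{word} is a finite composition of the maps $G_{a,b}$ in \eqref{e.G}. It is \emph{admissible at $x$} if $x$ and all its successive images lie in $\interior J$.

For $m\ge1$ put $c_m=|\alpha|(1-\gamma^{-m})/(1-\lambda^m)$. Let $Z$ be the set of $\alpha\ne0$ for which some $m$ satisfies $\log(\lambda^mc_m)=\varrho\log(\gamma^mc_m)$ with $\varrho\in\mathbb Q$. For given $m$ and $\varrho$, at most one value of $c_m$ solves this equation. So $Z$ is countable, and it depends only on $\lambda$ and $\gamma$.

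\begin{lemma}\label{l.interval}
Assume \eqref{e.alpha}. There are $y\in\bR$, $\theta>0$, and a nondegenerate compact interval $I\subset\interior J$ with the following property. For every $x\in I$ there are words $h^\pm$, admissible at $x$, such that
\[
h^\pm(x)\in\interior I\qquad\text{and}\qquad(h^+)'(x)>1>(h^-)'(x).
\]
\end{lemma}

\begin{proof}
\textbf{Case $\alpha>1$.} Here $\phi_0>0$. Take $\theta=1$, and let $I$ be a small interval centered at $x_0$ on which $\phi>0$ and $x_0\phi'/\phi>1$.

First let $y=0$. Given $x\in I$, use \eqref{e.irrational} to choose $a,b$ with $\gamma^b\lambda^a$ close to $x_0/\phi(x)$. Then $G_{a,b}(x)$ is close to $x_0$, and $G_{a,b}'(x)$ is close to $x_0\phi'(x)/\phi(x)>1$. By compactness, finitely many of these maps provide $h^+$ for all $x\in I$. They still do so for all $y$ close to $0$.

Now take $y=\gamma^{-b}x_0$ with $b$ large. For large $a$, the map $h^-=G_{a,b}=x_0+\gamma^b\lambda^a\phi$ sends $I$ into $\interior I$ and has derivative less than $1$.

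\medskip
\textbf{Case $\alpha<0$.} Here $\phi_0<0$. Let $m$ be large and put
\[
\theta=\frac{x_0(1-\gamma^{-m})}{|\phi_0|(1-\lambda^m)},\qquad y_0=x_0-\theta\lambda^m\phi_0 .
\]
For $y=y_0$, the maps $A=G_{m,0}$ and $B=G_{0,m}$ both fix $x_0$. Their multipliers there are $s_A=\lambda^mc_m$ and $s_B=\gamma^mc_m$. As $m\to\infty$, we have $\theta\to x_0/|\phi_0|$, so $A'\to0$ and $B'\to\infty$ uniformly on $J$. Thus, for large $m$, both $A$ and $B^{-1}$ are contractions of $J$ into $\interior J$. Moreover, $P=G_{0,m+1}=\gamma B$ satisfies $P(\xi)=x_0$ for some $\xi\in\interior J$ with $\xi<x_0$.

\emph{Expanding words.} The Koenigs coordinates
\[
\ell_A=\lim_{k\to\infty}s_A^{-k}(A^k-x_0),\qquad\ell_B=\lim_{l\to\infty}s_B^l(B^{-l}-x_0)
\]
exist as $C^1$ limits on $J$. They have positive derivatives, vanish at $x_0$, have derivative $1$ there, and linearize $A$ and $B^{-1}$, respectively. If $k,l\to\infty$ and $s_A^ks_B^l\to\tau$, then
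\[
B^l\circ A^k=\ell_B^{-1}\big(s_B^l\,\ell_B\circ A^k\big)\longrightarrow\ell_B^{-1}(\tau\,\ell_A).
\]
The convergence is $C^1$ on compact subsets of $\interior J$ where $\tau\ell_A\in\ell_B(\interior J)$, and the words are admissible there. Since $\alpha\notin Z$, every $\tau>0$ arises as such a limit.

The function $\psi=\ell_A\circ P$ is defined near $\xi$, vanishes at $\xi$, and has positive derivative. Also $\ell_B(\xi)<0$. So we can choose $x_1<\xi$ close to $\xi$, and a small interval $I$ centered at $x_1$, such that on $I$
\[
\psi<0\qquad\text{and}\qquad\frac{\ell_B(x_1)}{\ell_B'(x_1)}\cdot\frac{\psi'}{\psi}>1 .
\]
Given $x\in I$, take $\tau=\ell_B(x_1)/\psi(x)>0$. For suitable $k$ and $l$, the word $B^l\circ A^k\circ P$ sends $x$ close to $x_1$, with derivative close to the displayed quantity. By compactness, finitely many such words provide $h^+$ for all $x\in I$. They still do so for all $y\in[y_1,y_0]$, for some $y_1<y_0$.

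\emph{A contracting word.} Keep $\theta$ fixed, and write $A_y$ and $B_y$ for the maps with parameter $y\in[y_1,y_0]$. If $y_1$ is close to $y_0$, then $A_y$ and $B_y^{-1}$ are contractions of $J$ into $\interior J$. Let $\mathsf a(y)$ and $\mathsf b(y)$ be their fixed points. We have $A_{y_1}<A$ and $B_{y_1}<B$, and so $\mathsf a(y_1)<x_0<\mathsf b(y_1)$.

Consider the continuous function $y\mapsto B_y^{-l}(x_1)-\mathsf a(y)$. It is negative at $y_0$. It is positive at $y_1$ for large $l$, because $B_{y_1}^{-l}(x_1)\to\mathsf b(y_1)$. Fix such an $l$, and a value $y$ at which the function vanishes. Then $B_y^l(\mathsf a(y))=x_1$. For large $k$, the word $h^-=B_y^l\circ A_y^k$ is admissible on $I$, maps $I$ into $\interior I$, and has derivative less than $1$.
\end{proof}

\begin{thebibliography}{CCGWY19}

\bibitem[Aok92]{Aok92}
N.~Aoki. The set of Axiom A diffeomorphisms with no cycles. \emph{Bol. Soc. Brasil. Mat.}, 23:21--65, 1992.

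\bibitem[BBD16]{BBD16}
J.~Bochi, Ch.~Bonatti, and L.~J. D\'iaz. Robust criterion for the existence of nonhyperbolic ergodic measures. \emph{Comm. Math. Phys.}, 344:751--795, 2016.

\bibitem[BBI04]{BBI04}
M.~Brin, D.~Burago, and S.~Ivanov. On partially hyperbolic diffeomorphisms of 3-manifolds with commutative fundamental group. In \emph{Modern dynamical systems and applications}, pages 307--312. Cambridge University Press, 2004.

\bibitem[BD08]{BD08}
Ch.~Bonatti and L.~J. D\'iaz. Robust heterodimensional cycles and $C^1$-generic dynamics. \emph{J. Inst. Math. Jussieu}, 7:469--525, 2008.

\bibitem[BGHP20]{BGHP20}
Ch.~Bonatti, A.~Gogolev, A.~Hammerlindl, and R.~Potrie. Anomalous partially hyperbolic diffeomorphisms III: Abundance and incoherence. \emph{Geom. Topol.}, 24:1751--1790, 2020.

\bibitem[CCGWY19]{CCGWY19}
C.~Cheng, S.~Crovisier, S.~Gan, X.~Wang, and D.~Yang. Hyperbolicity versus non-hyperbolic ergodic measures inside homoclinic classes. \emph{Ergodic Theory Dynam. Systems}, 39:1805--1823, 2019.

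\bibitem[CP26]{CP26}
S.~Crovisier and R.~Potrie. Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms. arXiv:2607.04496.

\bibitem[Cro11]{Cro11}
S.~Crovisier. Partial hyperbolicity far from homoclinic bifurcations. \emph{Adv. Math.}, 226:673--726, 2011.

\bibitem[DG09]{DG09}
L.~J. D\'iaz and A.~Gorodetski. Non-hyperbolic ergodic measures for non-hyperbolic homoclinic classes. \emph{Ergodic Theory Dynam. Systems}, 29:1479--1513, 2009.

\bibitem[DGZ24]{DGZ24}
L.~J. D\'iaz, K.~Gelfert, and J.~Zhang. The amount of nonhyperbolicity for partially hyperbolic diffeomorphisms. arXiv:2405.12051.

\bibitem[GIKN05]{GIKN05}
A.~Gorodetski, Yu.~Ilyashenko, V.~Kleptsyn, and M.~Nalsky. Nonremovable zero Lyapunov exponents. \emph{Funct. Anal. Appl.}, 39:21--30, 2005.

\bibitem[Gou07]{Gou07}
N.~Gourmelon. Adapted metrics for dominated splittings. \emph{Ergodic Theory Dynam. Systems}, 27:1839--1849, 2007.

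\bibitem[GS22]{GS22}
S.~Gan and Y.~Shi. $C^r$-closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle. \emph{Adv. Math.}, 407, 2022.

\bibitem[Hay92]{Hay92}
S.~Hayashi. Diffeomorphisms in $\mathcal F^1(M)$ satisfy Axiom A. \emph{Ergodic Theory Dynam. Systems}, 12:233--253, 1992.

\bibitem[KH95]{KH95}
A.~Katok and B.~Hasselblatt. \emph{Introduction to the modern theory of dynamical systems}. Cambridge University Press, 1995.

\bibitem[KN07]{KN07}
V.~Kleptsyn and M.~Nalsky. Persistence of nonhyperbolic measures for $C^1$-diffeomorphisms. \emph{Funct. Anal. Appl.}, 41:271--283, 2007.

\bibitem[LT24]{LT24}
D.~Li and D.~Turaev. Persistence of heterodimensional cycles. \emph{Invent. Math.}, 236:1413--1504, 2024.

\bibitem[Pal00]{Pal00}
J.~Palis. A global view of dynamics and a conjecture on the denseness of finitude of attractors. \emph{Ast\'erisque}, 261:335--347, 2000.

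\bibitem[Pes04]{Pes04}
Ya.~Pesin. \emph{Lectures on partial hyperbolicity and stable ergodicity}. European Mathematical Society, 2004.

\bibitem[Ste58]{Ste58}
S.~Sternberg. On the structure of local homeomorphisms of Euclidean $n$-space, II. \emph{Amer. J. Math.}, 80:623--631, 1958.

\bibitem[SW24]{SW24}
Y.~Shi and X.~Wang. $C^r$-chain closing lemma for certain partially hyperbolic diffeomorphisms. \emph{Ergodic Theory Dynam. Systems}, 44, 2024.

\end{thebibliography}
\end{document}
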